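\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmmain}{Theorem \ref{main}}
\newtheorem*{corqm}{Corollary \ref{qm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ns}{{}^*}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\title{Solving Systems of Exponential Equations in Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the exponential-algebraic closedness conjecture for all complex abelian varieties: every free and rotund subvariety of the tangent bundle meets the graph of the exponential in a Zariski-dense set. By a theorem of Bays and Kirby, it follows that the complex field expanded by a Weierstrass $\wp$-function, or by the exponential of any simple abelian variety, is quasiminimal.
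\end{abstract}

\section{Introduction}

Zilber conjectured in \cite{Zil05} that a system of polynomial equations in $z_1,\dots,z_n$ and $e^{z_1},\dots,e^{z_n}$ has a complex solution, unless a dimension count or the functional equation of $\exp$ stands in the way. Bays and Kirby \cite{BK18} extended his framework to abelian varieties. They also showed that such solvability statements imply \textit{quasiminimality}: every definable subset of $\C$ is countable or cocountable.

Let $A$ be a complex abelian variety with Lie algebra $LA$, and write $(z,w)$ for the points of $TA=LA\times A$. For an abelian subvariety $B$, let $\pi_B$ denote each of the quotient maps from $LA$, $A$ and $TA$ to $L(A/B)$, $A/B$ and $T(A/B)$. An irreducible subvariety $V\subseteq TA$ is \textit{rotund} if $\dim\pi_BV\geq\dim A/B$ for all $B$. It is \textit{free} if for all $B\neq A$ neither $\pi_Bz$ nor $\pi_Bw$ is constant on $V$.

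\begin{conj}[\cite{BK18}, as formulated in \cite{Gal22}]\label{eac}
Every free and rotund subvariety of $TA$ contains a point $(z,\exp z)$.
\end{conj}

Two main cases are known. Aslanyan, Kirby and Mantova \cite{AKM} treated the varieties which dominate $LA$, the analogue of a theorem of Brownawell and Masser \cite{BM}. Gallinaro \cite{Gal21} treated products $L\times W$, where $L$ is a linear space with $\exp(L)$ dense in $A$, and he removed the density assumption in \cite{Gal22}. The paper \cite{Gal21} also contains a parallel theorem for the $j$ function. Aslanyan \cite{Asl26} has since proved the whole conjecture for $j$, extended to both half planes. In this paper we settle the abelian case.

\begin{thmmain}
Let $A$ be a complex abelian variety and $V\subseteq TA$ a free and rotund subvariety. Then the points $(z,\exp z)$ of $V$ are Zariski-dense in $V$.
\end{thmmain}

\begin{corqm}
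The complex field expanded by the graph of the exponential of a simple abelian variety is quasiminimal. In particular, so is $(\C,+,\cdot,\wp)$ for every Weierstrass function $\wp$.
\end{corqm}

One would like to translate $V$ to infinity until it looks like a product $L\times W$. The system
$$f(\wp(x),\wp(y))=0,\qquad h(\wp(x^2),\wp(xy),\wp(y^2))=0$$
shows why this is not enough. Far from the origin the last three arguments move much faster than the first two. So $x$ and $y$ are constant on every limit plane $L$, and $L\times W$ is not rotund. We must instead solve the slow equation first, and then solve the fast one along its solution set. In general we also have to deal with nested exponentials, and with the fact that an expression such as $\wp(x^2)$ can be constant on a lattice.

In Section 2 we put the system in a triangular form, and refine the theorem of \cite{Gal22}. In Section 3 we show that a variety can be rescaled, at different rates along different abelian subvarieties, so that it stays non-degenerate in the limit. In Section 4 we solve the equations from the slowest to the fastest. We do so in families whose periods depend polynomially on an integer, so that Ax's theorem can rule out coincidences on lattices. Section 5 contains the application to quasiminimality.

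The use of Ax's theorem to obtain transversality comes from \cite{K19,Gal21}. Perturbing a solution of a limiting system is a standard device, used for instance in \cite{BM,Gal21,Asl26}.

\section{Abelian Varieties}

\subsection{Background and Notation}

A \textit{subgroup} of an abelian variety always means an abelian subvariety; there are countably many. A \textit{period} is an element of $\ker\exp$. We write $u$ for a local logarithm of $w$, and identify tangent spaces with subspaces of Lie algebras by translation. Images of varieties are replaced by their Zariski closures. For subgroups $C\subseteq B$, we write $V(C,B)$ for the image of $V$ in $L(A/C)\times A/B$.

Unless a field is named, \textit{generic} refers to a countable algebraically closed subfield of $\C$ over which the varieties in question and all subgroups are defined.

\begin{fact}[Ax \cite{Ax72}; see also \cite{K09}]\label{ax}
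Let $K\supseteq\C$ be algebraically closed. Let $(u,w)$ be a $K[[x_1,\dots,x_n]]$-point of $TA$ such that $du$ is the logarithmic differential of $w$, and let $f$ be a tuple of power series. If $H$ is the smallest subgroup with $\pi_Hu$ constant, then
$$\trdeg_K(u,w,f)\geq\dim H+\rk d(u,f).$$
Hence, if $u$ lies in a translate of a linear space $L$,
\begin{equation}\label{axlin}
\trdeg_K(w,f)\geq\dim LH/(LH\cap L)+\rk d(u,f).
\end{equation}
\end{fact}

\begin{lem}\label{rank}
The generic rank of $dz-du$ on an irreducible $V\subseteq TA$ is $\min_B(\dim\pi_BV+\dim B)$. In particular:
\begin{itemize}
\item[(a)] $V$ is rotund if and only if this rank is $\dim A$.
\item[(b)] Given a linear space $E\leq LA$ and an irreducible $W\subseteq A$, there is a subgroup $B$ such that a generic tangent space $P$ of $W$ satisfies
$$E\cap P\subseteq LB=(E\cap LB)+(P\cap LB).$$
\end{itemize}
\end{lem}

\begin{proof}
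The rank is clearly at most the minimum. Let $B$ be the smallest subgroup with $dz(\ker(dz-du))\subseteq LB$ at a generic point, and let $e$ be the dimension of this kernel. The level set of $z-u$ through the point has dimension $e$, and $B$ is the smallest subgroup modulo which $z$ is constant on it. By Fact \ref{ax} its Zariski closure has dimension at least $e+\dim B$. It lies in a generic fibre of $V\to\pi_BV$, so $\dim V-e\geq\dim\pi_BV+\dim B$.

For (b) take $V=E\times W$. Then $\dim(E+P)=\dim\pi_BE+\dim\pi_BP+\dim B$. This forces $LB\subseteq E+P$ and $\pi_BE\cap\pi_BP=0$, which gives (b).
\end{proof}

Let $W$ be an irreducible subvariety of an abelian variety $G$, and let $S(W)$ be the span of the Pl\"ucker vectors of its tangent spaces. For subgroups $D'\subseteq D$, let $W[D/D']$ be a component of a generic fibre of $\pi_{D'}W\to\pi_DW$, translated into $D/D'$. Given a flag $G=D_0\supseteq\dots\supseteq D_n=0$ and $P\leq LG$, put $\gr P=\bigoplus_i(P\cap LD_{i-1})/(P\cap LD_i)$.

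\begin{lem}\label{span}
The space $S(W[D/D'])$ does not depend on the choices made. As $P$ runs over the generic tangent spaces of $W$, the Pl\"ucker vectors of $\gr P$ span $S(\prod_iW[D_{i-1}/D_i])$.
\end{lem}

\begin{proof}
An invariant holomorphic form $\alpha$ of degree $\dim W$ annihilates $S(W)$ exactly when $\int_W\alpha\wedge\bar\alpha=0$. So $S(W)$ depends only on the homology class of $W$. The components of generic fibres form one irreducible family, which proves the first claim.

The $i$-th summand of $\gr P$ is tangent to a fibre of $\pi_{D_i}W\to\pi_{D_{i-1}}W$. Move the point inside a fibre of $W\to\pi_{D_{n-1}}W$. Then the first $n-1$ summands are fixed, while the Pl\"ucker vectors of the last one span $S(W[D_{n-1}/0])$. The second claim follows by induction on $n$.
\end{proof}

For fixed $E$ and $b$, the condition $\dim(P\cap E)\geq b$ is linear in the Pl\"ucker vector of $P$. So it holds for all the spaces $\gr P$ if and only if it holds for all tangent spaces of the product. We will often use Lemma \ref{span} in this way.

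\begin{rem}\label{split}
Let $G=\prod_iG_i$, and let $\theta_s$ act on $LG_i$ by $s^i$. For any subgroup $B$, the limit of $\theta_sLB$ as $s\to0$ is a graded space of $LB$. It is therefore the Lie algebra of a product of subgroups of the $G_i$.
\end{rem}

\subsection{Real Subtori}

The next lemma refines the main theorem of \cite{Gal22}. As there, the proof starts by integrating an invariant form over $W$.

\begin{lem}\label{torus}
Let $L\leq LG$ be a linear space contained in no $LB$ with $B\neq G$, and let $\mathbb T$ be the Euclidean closure of $\exp(L)$. Let $W\subseteq G$ be irreducible, with $L+P=LG$ for some tangent space $P$. Then for every $a\in G$, the set $W\cap(a+\mathbb T)$ is not covered by countably many proper subvarieties of $W$.
\end{lem}

\begin{proof}
We may take $a=0$. Cutting by generic hyperplanes, we may assume $\dim W=\codim L$. Let $\mathfrak t$ be the Lie algebra of $\mathbb T$, and $\psi:LG/L\to G/\mathbb T$ the natural map. Fix a compact ball $\mathcal D\subseteq LG$ which maps onto $G$. For $W'\subseteq W$, let $E(W')$ be the image of $\mathcal D\cap\exp^{-1}W'$ in $LG/L$.

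The volume form $\beta$ of $LG/L$ induces a non-zero positive measure on $W$. A non-trivial character of $G/\mathbb T$ has the form $\chi=e^{i\theta}$, with $\theta$ a non-zero real linear form on $LG/L$. So $\chi\beta$ is exact and $\int_W\chi\beta=0$. Hence the measure pushes forward to a positive multiple of Haar measure on $G/\mathbb T$.

The fibres of $\mathcal D\cap\exp^{-1}W\to LG/L$ have boundedly many isolated points, as this map is subanalytic. By Fubini's theorem, $E(W)$ therefore meets almost every fibre of $\psi$ in a set of measure at least some $c>0$. Since $E(W)$ is compact, this measure is upper semicontinuous. So $E(W)\cap\psi^{-1}(0)$ has positive measure.

It remains to show that if $W'\subseteq W$ is irreducible and $E(W')\cap\psi^{-1}(0)$ has positive measure, then $W'=W$. Put $\mathfrak c=\mathfrak t+i\mathfrak t$. A complex submanifold of $\mathfrak c/L$ of positive codimension meets $\mathfrak t/L$ in a null set. So $\exp^{-1}W'$ contains a connected complex manifold which lies in a translate of $\mathfrak c$ and submerses to the corresponding translate of $\mathfrak c/L$. Let $H$ be the smallest subgroup modulo which this manifold is a point. Then $LH+L\supseteq\mathfrak c$. Thus $LH+L=LH+\mathfrak t$ is a complex space spanned over $\R$ by periods. It contains $L$, so it is $LG$. Now (\ref{axlin}), applied to $\mathfrak c$, gives $\dim W'\geq\codim\mathfrak c+\dim\mathfrak c/L=\dim W$.
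\end{proof}

\subsection{A Triangular Form}

Let $V$ be rotund with $\dim V=\dim A$. A subgroup $B$ is \textit{tight} if $\dim\pi_BV=\dim A/B$. By submodularity of transcendence degree, if $B$ and $B'$ are tight then so are $B+B'$ and the identity component of $B\cap B'$.

\begin{rem}\label{tight}
Suppose that $H\subseteq B$, that $B$ is tight, and that $\pi_Hz$ is constant on a component of a generic fibre of $V\to\pi_BV$. Then $\dim\pi_HV\leq\dim\pi_BV+\dim B/H$, so $H$ is tight.
\end{rem}

\begin{defn}
Let $G,G'$ be abelian varieties. Let $Y\subseteq LG\times G'$ be of pure dimension, $W\subseteq G$ irreducible and $L\leq LG'$ linear. The triple $(Y,W,L)$ is \textit{transversal} if, for some smooth $p\in Y$ and some tangent space $P$ of $W$, the map $T_pY\to LG/P\oplus LG'/L$ is an isomorphism.
\end{defn}

\begin{prop}\label{tower}
Let $B_0\neq0$ be tight. There are subgroups
$$B_{-1}=B_0\supsetneq B_1\supseteq\dots\supseteq B_r=B_{r+1}=0,$$
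irreducible subvarieties $W_j$ of $G_j=B_{j-1}/B_j$, and for $0\leq j\leq r$ a set of \emph{$j$-admissible} pairs $(C,B)$ with $B_{j+1}\subseteq C\subseteq B_j\subseteq B\subseteq B_{j-1}$, as follows. We write $W[D/D']$ for $W_j[D/D']$ when $D/D'$ is a subquotient of $G_j$.

The pair $(B_j,B_{j-1})$ is $j$-admissible. If $(C,B)$ is $j$-admissible and $B_j\subseteq B^+\subseteq B$, there is a $j$-admissible $(C^+,B^+)$ with $C^+\subseteq C$ such that:
\begin{itemize}
\item[(a)] If $Y$ is a generic fibre of $V(C^+,B^+)\to V(C,B)$, and $L$ is complementary to a tangent space of $W[B/B^+]$, then $(Y,W[C/C^+],L)$ is transversal.
\item[(b)] If $B^+=B_j$, we may take $C^+=B_{j+1}$.
\item[(c)] If $W[B/B^+]=B/B^+$, we may instead take $C^+=C$, and $V(C,B^+)$ is the full preimage of $V(C,B)$.
\end{itemize}
\end{prop}

\begin{proof}
For a descending sequence of subgroups which starts at $B_{-1}=B_0$ and is eventually zero, put $m_j=\dim V(B_j,B_{j-1})-\dim A/B_{j-1}$. These numbers are non-negative by rotundity, and vanish for $j=0$ and for large $j$. Choose a sequence minimizing $\sum m_j$; it plays the part of an optimal dual solution in a weighted matching problem. After a shift, $B_1\neq B_0$.

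Take independent generic points $p_1,\dots,p_{r+1}$ of $V$. Consider the fibre of $V(B_j,B_{j-1})\to V(B_{j-1},B_{j-2})$ through the image of $p_j$, and let $X_j\subseteq LG_j\times G_{j-1}$ be a translate of its component at that point. Then $X=\prod X_j$ is a subvariety of $T(\prod G_j)$ of dimension $\dim B_0$.

\textbf{Claim}: $X$ is rotund.

Suppose a subgroup $D$ violates rotundity. The map $(\theta_s,s\theta_s)$ acts by a scalar on the tangent space $\mathcal X_j$ of each $X_j$, and sends $LD\oplus LD$ to $\theta_sLD\oplus\theta_sLD$. By Remark \ref{split} and semicontinuity, we may assume $D=\prod B_j'/B_j$ with $B_j\subseteq B_j'\subseteq B_{j-1}$. The sequence $(B_j')$ has
$$m_j'=m_{j-1}+\dim\pi_DX_j-\dim B_{j-2}/B_{j-1}'.$$
So $\sum m_j'=\sum m_j+\dim\pi_DX-\codim D<\sum m_j$. This proves the claim.

By Lemma \ref{rank}, the map $(\xi_j)\mapsto(dz(\xi_j)-du(\xi_{j+1}))$ is an isomorphism $\bigoplus\mathcal X_j\to\bigoplus LG_j$. Put $P_{r+1}=0$ and $P_j=du(\{\xi\in\mathcal X_{j+1}\mid dz(\xi)\in P_{j+1}\})$. If $(\xi_i)$ is the preimage of $v\in LG_{j+1}$, descending induction gives $dz(\xi_i)\in P_i$ for $i>j+1$, and so $dz(\xi_{j+1})\in v+P_{j+1}$. Also, any $\xi\in\mathcal X_{j+1}$ with $dz(\xi)\in P_{j+1}$ and $du(\xi)=0$ extends to an element of the kernel, so it is zero. We obtain exact sequences
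\begin{equation}\label{exact}
0\to P_j\to\mathcal X_{j+1}\to LG_{j+1}/P_{j+1}\to0.
\end{equation}
Let $W_{r+1}=0$, and let $W_j$ be the image in $G_j$ of the component at $p_{j+1}$ of the fibre of $X_{j+1}\to LG_{j+1}/P_{j+1}$. As $p_{j+1}$ is independent of $P_{j+1}$, the space $P_j$ is a generic tangent space of $W_j$. Moving $p_{j+1}$ generically in that fibre gives the other generic tangent spaces, and changes none of the dimensions below.

Fix $j$, and abbreviate $L(B/B_j)$ and $L(C/B_{j+1})$ to $LB$ and $LC$. Let $\mathcal X(C,B)$ be the subspace of $\mathcal X_{j+1}$ on which $dz\in LC$ and $du\in LB$. Call $(C,B)$ admissible if (\ref{exact}) restricts to an exact sequence
$$0\to P_j\cap LB\to\mathcal X(C,B)\to LC/(P_{j+1}\cap LC)\to0.$$
Given $B^+$, apply Lemma \ref{rank}(b) in $C/B_{j+1}$ to $E=dz(\mathcal X(C,B^+))$ and $P=P_{j+1}\cap LC$. The resulting subgroup $C^+$ makes $(C^+,B^+)$ admissible. The pairs in (b) and (c) are admissible by inspection. In all cases, the quotient of the sequences for $(C,B)$ and $(C^+,B^+)$ is
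$$0\to P'\to T_pY\to L(C/C^+)/P''\to0,$$
where $P'$ and $P''$ are generic tangent spaces of $W[B/B^+]$ and $W[C/C^+]$. This gives (a), and the last assertion of (c).
\end{proof}

\section{Rescaling at Infinity}

\subsection{Background and Notation}

We work in a $(2^{\aleph_0})^+$-saturated nonstandard extension. We write $\st$ for the standard part, $a\approx b$ if $a-b$ is infinitesimal, and $a\ll b$ if $a/b$ is infinitesimal. The \textit{magnitude} of a number is its class in the value group $\Gamma$ of the ring of bounded elements. Abelian varieties and their subgroups are always standard, and varieties over $\ns\C$ have standard degree.

\textit{Definable} means definable with parameters in $\ns\R_{\mathrm{an}}$. So $\exp$ is definable on standard balls. A \textit{box} is the extension of a standard open polydisc. A standard point is \textit{very general} if it avoids a suitable meagre set. Its \textit{monad} is the set of points infinitely close to it.

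We need the following consequences of \cite{vdD} and of the preparation theorem of \cite{LR}.

\begin{fact}\label{omin}
\begin{itemize}
\item[(a)] The standard part of a definable set is definable in $\R_{\mathrm{an}}$, and has no larger dimension.
\item[(b)] Let $f$ be a definable map on a box. Away from a nowhere dense standard definable set, $f$ is continuous. There it also has locally constant magnitude if it is scalar, and $\st f$ is constant on monads if $f$ maps to a standard projective variety.
\item[(c)] Add a predicate for the bounded elements. Then definable subsets of $\Gamma^n$ are semilinear, and a definable function to $\Gamma$ is piecewise the magnitude of a function definable in $\ns\R_{\mathrm{an}}$.
\end{itemize}
\end{fact}

\begin{rem}\label{tools}
We will use these facts in three ways.

(i) If the standard parts of finitely many definable sets cover a ball of standard radius $\varepsilon$, then one of the sets contains a ball of radius $c\varepsilon$. To see this, apply (a) to their boundaries. By saturation, the standard constant $c>0$ depends only on the defining formulas.

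(ii) Consider a definable holomorphic map from an $n$-dimensional analytic set to $\ns\C^n$. If its image contains a box, then it has a definable holomorphic section over a smaller box. This follows from definable choice and (a).

(iii) Let $\nu(a,r)\in[0,1]$ be definable, where $r$ is a tuple of positive numbers and $a$ runs over some set of standard points. Suppose that multiplying the entries of $r$ by factors in $[1/m,m]$ changes $\nu$ by a factor $O(m^{O(1)})$. Then the magnitude of $\nu$ attains a maximum. So does any continuous piecewise linear function of the magnitudes of $r$ which is bounded above, on the set where $\nu\not\approx0$, if that set is non-empty.

Indeed, for fixed $a$ the magnitude of $\nu$ is continuous and piecewise linear by (c), so the maxima exist. They are definable functions of $a$ with values in $\Gamma$. By (b), (c) and induction on dimension, such functions take finitely many values on standard points.
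\end{rem}

\subsection{Good Scales}

Let $(Y,W,L)$ be transversal, with $W$ and $L$ standard and $Y$ defined over $\ns\C$. For the sake of an induction we fix a decomposition $G=\prod G_i$, $W=\prod W_i$ with $G_i\neq0$; one factor is allowed. Only the spaces $LB$ and the tangent spaces of $W$ matter, so we may change $G$ by an isogeny. The letter $P$ denotes a standard generic tangent space of $W$.

A \textit{scale} is a linear map $\rho$ of the following kind. We decompose each $LG_i$ as a direct sum of Lie algebras of subgroups, and $\rho$ multiplies each summand by a positive hyperreal, its \textit{weight}. Changing the weights by bounded factors, we may assume that distinct weights have distinct magnitudes. Then $\st(\rho^{-1}P)=\gr P$, for the flags in the $G_i$ whose smaller members carry the larger weights. Let $W_\rho$ be the associated product from Lemma \ref{span}. It has one factor for each eigenspace of $\rho$ in each $LG_i$.

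Fix a standard compact ball $\mathcal D\subseteq LG'$ which maps onto $G'$.

\begin{defn}
For $0<\sigma\leq1$, let $\nu(\rho,\sigma,P)$ be the supremum of the $\varepsilon\leq1$ for which the image of
$$\{(\rho^{-1}z,\sigma^{-1}u)\mid(z,\exp u)\in Y,\ |\rho^{-1}z|\leq1/\varepsilon,\ u\in\mathcal D\}$$
in $LG/\rho^{-1}P\oplus LG'/L$ contains a ball of radius $\varepsilon$. The pair $(\rho,\sigma)$ is \textit{good} if $\nu(\rho,\sigma,P)\not\approx0$ for some $P$. The scale $\rho$ is \textit{good} if $(\rho,1)$ is.
\end{defn}

By Remark \ref{tools}(i), enlarging $\mathcal D$ changes $\nu$ by at most a bounded factor. By the same remark and Lemma \ref{span}, $\rho$ is good if and only if $(\st(\rho^{-1}Y),W_\rho,L)$ is transversal.

We begin with linear spaces. The proof follows the idea of Langton's semistable reduction \cite{Lan}.

\begin{lem}\label{linear}
Let $E\leq\ns LG$ be complementary to some $P$. Then there are $\rho$ and $P$ such that $\st(\rho^{-1}E)$ and $\st(\rho^{-1}P)$ are complementary.
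\end{lem}

\begin{proof}
Let $\nu=|e\wedge p|$, where $e$ and $p$ are unit Pl\"ucker vectors of $\rho^{-1}E$ and $\rho^{-1}P$. By Remark \ref{tools}(iii), choose $\rho$ and $P$ maximizing the magnitude of $\nu$. Suppose $\nu\approx0$. Then $\bar E=\st(\rho^{-1}E)$ meets every tangent space $P'$ of $W_\rho$ non-trivially.

Let $\theta_s$ be as in Remark \ref{split}, for the factors of $W_\rho$. It preserves every $P'$. So for each $s\neq0$, Lemma \ref{rank}(b) applied to $\theta_s^{-1}\bar E$ gives a subgroup $B$ with
$$\dim(\bar E\cap\theta_sLB)+\dim(P'\cap\theta_sLB)>\dim B\quad\text{for all }P'.$$
One $B$ works for infinitely many $s$, and hence for all. Letting $s\to0$, we get a product subgroup $B$ such that
$$\delta:=\dim(\bar E\cap LB)+\dim(\gr P\cap LB)-\dim B>0.$$
Let $\rho'$ be multiplication by $s$ on $LB$, and the identity on a complementary product subgroup. Then $\rho\rho'$ is a scale. For standard $s\geq1$, passing to it multiplies $\nu$ by at least $cs^\delta$, with $c>0$ standard and independent of $s$. By overspill the same holds for some infinite $s$, contradicting maximality.
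\end{proof}

\begin{prop}\label{scale}
For every $R\in\ns\R$ there is a good scale with all weights at least $R$.
\end{prop}

\begin{proof}
Call a standard transversal triple, with $Y$ irreducible and a given decomposition of $W$, \textit{bad} if it has no good scale with all weights infinite. We first show that a failure of the proposition produces a bad triple. We then show that bad triples do not exist.

\textbf{Step 1: a maximal pair.} Let $p$ be any point at which $(Y,W,L)$ is transversal. We may assume that $R$ is infinite and $R\geq|z(p)|$. Put $Y_p=Y-(z(p),0)$.

Apply Lemma \ref{linear} to $E=dz(\{\xi\in T_pY\mid du(\xi)\in L\})$. Multiply the resulting scale by a very small number, and take $\sigma$ much smaller still. By the inverse function theorem at $p$, this gives a good pair for $Y_p$. By Remark \ref{tools}(iii), choose a good pair $(\rho,\sigma)$ for $Y_p$ maximizing the magnitude of $\min(\sigma,r/R)$, where $r$ is the least weight. If this minimum is not infinitesimal, a bounded multiple of $\rho$ is as required. So assume it is infinitesimal.

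\textbf{Step 2: its limit.} Put $\zeta=\rho^{-1}z$. Take a holomorphic section over a ball of standard radius in the image which defines $\nu$, and let $u_0$ be a value of $u$ on it.

If $\sigma\not\approx0$, put $B'=G'$. If $\sigma\approx0$, then along the section $\st u$ lies in a translate of $L$, and we let $B'$ be the smallest subgroup modulo which $\st u$ is constant. Put
$$L'=L\cap LB',\qquad F=LG'/(L+LB'),\qquad\xi=\sigma^{-1}(u-u_0)\in\ns F.$$
Then $\xi$ is a holomorphic function of $w$ on a standard neighbourhood of the coset of $B'$ containing $\st w$. We identify that coset with $B'$. Let $Y'\subseteq(LG\oplus F)\times B'$ be the Zariski closure of $\st(\zeta,\xi,w)$ along the section.

Let $\mathcal Y$ be the set of all $(\zeta,\xi,w)$ coming from points of $Y_p$ over this neighbourhood. It is definable, so it has locally bounded volume. By Bishop's theorem \cite{Ch}, $\st\mathcal Y$ is analytic of dimension $\dim Y$. Its part over $B'$ is closed, analytic and definable, and hence algebraic by the definable Chow theorem \cite{PS}. Therefore
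$$Y'\subseteq\st\mathcal Y,\qquad\dim Y'\leq\dim Y=\codim W+\dim F+\dim LB'/L'.$$

Regard $F$, if it is non-zero, as the Lie algebra of one more factor of $G$. We claim that $(Y',W_\rho\times\{0\},L')$ is transversal. This is clear if $\sigma\not\approx0$. Otherwise consider the level set of $u\bmod L'$ on $Y'$ through a generic point of the limiting section. It contains the germ of that section, so $(\zeta\bmod\gr P,\xi)$ has rank $\codim W+\dim F$ on it. By (\ref{axlin}), its codimension in $Y'$ is at least $\dim LB'/L'$. Comparing with the bound on $\dim Y'$ proves the claim.

\textbf{Step 3: this triple is bad.} Suppose not. By Lemma \ref{span} we can choose $P$ so that $\gr P\oplus0$ witnesses the goodness of a scale with infinite weights. By transfer, there are $\varepsilon>0$ and standard scales $\rho'\oplus\rho''$ on $LG\oplus F$, with a fixed decomposition and arbitrarily large least weight $m$, for which $\nu\geq\varepsilon$ on $Y'$. Since $\rho'$ respects the factors of $W_\rho$, the product $\rho\rho'$ is a scale. As $Y'\subseteq\st\mathcal Y$, Remark \ref{tools}(i) gives
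$$\nu(\rho\rho',\min(1,m\sigma),P)\geq c\varepsilon$$
on $Y_p$, with $c$ independent of $m$. By overspill this holds for some infinite $m$, contradicting Step 1.

\textbf{Step 4: there are no bad triples.} Let $\mathcal H$ be the algebraic group generated by the translations of $LG$ and the scalings of the separate $LG_i$. Choose a bad triple for which
$$(\dim G',\ \dim G,\ -\#\{G_i\},\ -\dim\mathcal S)$$
is lexicographically least, where $\mathcal S\leq\mathcal H$ is the identity component of the stabilizer of $Y$.

Run Steps 1--3 at any transversal point $p\in\ns Y$. By minimality, $B'=G'$ and $\rho$ is scalar on each $LG_i$. So $Y'$ is a component of $\st(hY)$, where $h\in\ns\mathcal H$ and $h(z(p))=0$. Compactify $LG$ to a projective space, and consider the orbit of $Y$ in the Chow variety. Cycles on the boundary of the orbit have stabilizers of dimension greater than $\dim\mathcal S$, and so do their components. By minimality, the standard part of the Chow point of $hY$ lies in the orbit itself. As the orbit map is open, $h=h_1s$ with $h_1$ near-standard and $s\in\ns\mathcal S$. Thus $s(z(p))$ is bounded. Since $p$ was arbitrary in a dense open set, every $\mathcal S$-invariant polynomial in $z$ is bounded on $Y$, and hence constant on $Y$.

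After translating $Y$, the group $\mathcal S$ is generated by a torus of scalings and a linear space $\ell$ of translations. Group the factors according to the character $\chi$ by which the torus acts. This gives $G=\prod G_\chi$, $\ell=\bigoplus\ell_\chi$ and $P=\bigoplus P_\chi$, where $P$ witnesses transversality. In particular $\ell\cap P=0$.

Suppose $\ell_\chi\oplus P_\chi=LG_\chi$ for some $\chi$. Projecting away from $G_\chi$ gives a transversal triple, which is not bad by minimality. Take a good scale for it with infinite weights, and give $LG_\chi$ a sufficiently large weight. As $Y$ is invariant under $\ell_\chi$, the result is good for $Y$, a contradiction.

So for each $\chi$ there is a non-zero linear form $f_\chi$ on $LG_\chi$ vanishing on $\ell_\chi+P_\chi$. By transversality the $f_\chi$ are algebraically independent on $Y$. Hence no non-trivial monomial in them is $\mathcal S$-invariant. That is, no non-trivial sum of the characters $\chi$ with coefficients in $\mathbb N$ is zero. By Gordan's theorem, some one-parameter subgroup of the torus acts with a positive exponent on every factor. Its value at an infinite real number is a scale with infinite weights which fixes $Y$ and $P$. This scale is good, a contradiction.
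\end{proof}

\begin{coro}\label{family}
Let $\Sigma\subseteq\C^n$ be a closed subvariety. Let $(Y_s)_{s\in\Sigma}$ be a family given by a morphism to a Chow variety, with every $(Y_s,W,L)$ transversal. There are standard $\varepsilon,b>0$, and finitely many decompositions and spaces $P$, with the following property. For all infinite $R$ and all $s\in\ns\Sigma$ with $|s|\leq R$, one of them gives a scale with weights in $[R,R^b]$ and $\nu(\rho,1,P)\geq\varepsilon$ on $Y_s$.
\end{coro}

\begin{proof}
Proposition \ref{scale} and saturation give the statement for some $\varepsilon_0$ and for all $R$ and $s$, without the upper bound on the weights. Let $R$ be standard and $|s|\leq R$. By transfer, $Y_{\st s}$ has such a scale which is standard. By Remark \ref{tools}(i), it has $\nu\geq\varepsilon:=c\varepsilon_0$ on $Y_s$. So for this $\varepsilon$, and each real $R$, some finite upper bound on the weights suffices for all $|s|\leq R$. The infimum of these bounds is a function of $R$ definable in $\R_{\mathrm{an}}$, and so it grows at most polynomially.
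\end{proof}

\section{Solving the Equations}

\subsection{Background and Notation}

Fix an infinite $t>0$. A number is \textit{moderate} if it is $O(t^n)$ for some $n\in\mathbb N$, and \textit{negligible} if it is $O(t^{-n})$ for all $n\in\mathbb N$. It is \textit{large} if it is moderate and at least $t^{c}$ for some standard $c>0$. The moderate numbers modulo the negligible ones form an algebraically closed field $K\supseteq\C$, Robinson's asymptotic field \cite{Rob}. The standard part induces a place of $K$.

Let $V\subseteq TA$ be rotund with $\dim V=\dim A$. Let $k\subseteq\C$ be a countable algebraically closed field of definition for $V$ and all subgroups.

Consider a definable holomorphic map $\phi=(z,\exp u)$ from a box to some $V(C,B)$, with $z$ moderate and $u$ bounded. We only evaluate it at points whose standard part lies in the box. By Cauchy's estimates, its Taylor expansions reduce to power series over $K$. We call $\phi$ \textit{generic} over a subfield of $K$ if no polynomial over that subfield, non-zero on $V(C,B)$, is negligible along $\phi$.

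By the two-constants theorem, a moderate holomorphic function which is negligible on a smaller box is negligible everywhere, together with its derivatives. The same holds if all its Taylor coefficients at one point are negligible. Together with Fact \ref{omin}(b), this gives the following.
\begin{itemize}
\item $\phi$ is generic if and only if one, or equivalently each, of its Taylor expansions is a generic point. It suffices that one value be generic.
\item If $\phi$ is generic over a countable field, then so are all its values on the monad of a very general point.
\item Genericity survives restriction to a polydisc of non-negligible radius.
\end{itemize}

\begin{defn}
A \textit{period polynomial} is a polynomial $\lambda(\tau)$ of standard degree whose coefficients are moderate periods. An \textit{arc} on $V$ is a definable holomorphic map
$$\tau\mapsto(z,w)=(\lambda(\tau)+u(\tau),\exp u(\tau))\in\ns V,\qquad|\tau|<N,$$
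where $N$ is large, $\lambda$ is a period polynomial and $u$ is bounded. A \textit{subarc} is an arc obtained by a substitution $\tau\mapsto\tau_0+d\tau$ with $\tau_0,d\in\ns\mathbb Z$ and $d\neq0$.
\end{defn}

At integers $\tau$, an arc lies on the graph of $\exp$. We view it as a map on a box in the variable $\tau/N$. Whenever we shrink a box, we put the new origin at an integer value of $\tau$. Constancy and transcendence degrees along an arc refer to its Taylor expansion over $K$.

\begin{lem}\label{arctight}
If an arc is generic over $k$, then the smallest subgroup $H$ with $\pi_Hu$ constant is tight.
\end{lem}

\begin{proof}
By Fact \ref{ax} with $f=\tau$, we have $\trdeg_{K(\tau)}(z,w)\geq\dim H$. The point $\pi_H(z,w)$ is rational over $K(\tau)$. So the generic fibre of $V\to\pi_HV$ has dimension at least $\dim H$.
\end{proof}

\begin{lem}\label{weyl}
Let $h$ be an internal holomorphic map from a disc of large radius $N$ to $\ns LA$, with moderate values. There are an integer $d\geq1$, a large $N'\leq N^{1/2}/d$, a period polynomial $\lambda$ and a standard $a$ such that $h(d\tau)\approx\lambda(\tau)+a$ for $|\tau|<N'$.
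\end{lem}

\begin{proof}
On $|\tau|\leq N^{1/2}$, the map $h$ is infinitely close to a Taylor polynomial $\sum_{i\leq n}h_i\tau^i$ with $n$ standard. We use simultaneous polynomial recurrence (see \cite{May}): given finitely many real polynomials without constant term and $X\geq1$, there is a positive integer $d\leq X$ at which they are all within $O(X^{-c})$ of integers. Here $c>0$ and the implied constant depend only on the number and degrees of the polynomials.

Write the $h_i$ in a basis of periods. We get $d\leq N^{1/4}$ such that $d^ih_i$ is within $N^{-c}$ of a period for $1\leq i\leq n$, for some standard $0<c<1/4$. Take $N'=N^{c/2n}$, and reduce $h_0$ modulo periods.
\end{proof}

A period polynomial which is bounded on a large disc is constant. So the polynomial $\lambda$ of this lemma is compatible, up to a constant period, with any period polynomial already attached to a quotient of $h$.

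\subsection{Lifting Arcs}

\begin{prop}\label{lift}
Let $B_0$ be a minimal non-zero tight subgroup. Suppose $z$ is not constant on the components of generic fibres of $V\to\pi_{B_0}V$. Then every arc on $\pi_{B_0}V$ which is generic over $\C$ has a subarc which lifts to an arc on $V$ generic over $k$.
\end{prop}

\begin{proof}
Apply Proposition \ref{tower}. Let $(C,B)$ be $j$-admissible, and put $e=\dim V(C,B)-\dim A/B$. A \textit{chart} for $(C,B)$ is a definable holomorphic map $\phi=(z,w)$ to $V(C,B)$, with $z$ moderate, on a box in the variables $x\in\ns\C^e$ and $\tau/N$. It must satisfy three conditions.
\begin{itemize}
\item[(C1)] It is generic over $k$, and it projects to a subarc of the given arc.
\item[(C2)] $\pi_Bz=\lambda(\tau)+u$ and $w=\exp u$, with $\lambda$ a period polynomial and $u$ bounded.
\item[(C3)] There are a flag $B=D_0\supsetneq\dots\supsetneq D_n=C$ through $B_j$ and moderate weights $1\ll r_1\ll\dots\ll r_n$, as follows. Let $z_i$ be the component of $z$ in $L(D_{i-1}/D_i)$, for a standard linear splitting. Then the maps
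$$\zeta_i=(z_i(x,\tau)-z_i(0,\tau))/r_i$$
are bounded. Moreover, for generic tangent spaces $P_i$ of $W[D_{i-1}/D_i]$, the map $x\mapsto(\st\zeta_i\bmod P_i)_i$ is somewhere a local isomorphism.
\end{itemize}
Thus the equations modulo $B$ are solved at integers $\tau$, and the $r_i$ are the speeds of the next coordinates. The given arc is a chart for $(B_0,B_0)$, and we want a chart for $(0,0)$. It suffices to show that $\dim B+\dim C$ can be lowered while $B\neq0$. If $(C,B)=(B_{j+1},B_j)$, we first increase $j$.

\textbf{Claim}: At a very general point, the Taylor expansion of $\phi$ in $x$ is Zariski-dense over $K$ in a component of a fibre of $V(C,B)\to\pi_{B_0}V$. Hence $\phi$, like the given arc, is generic over $\C$.

Let $H$ be the smallest subgroup with $B\subseteq H\subseteq B_0$ and $\pi_Hz$ constant in this expansion. By (C2), (C3) and Fact \ref{ax}, the expansion has transcendence degree at least $e+\dim H/B$. It lies in a generic fibre of $V(C,B)\to\pi_HV$, which has dimension $e+\dim A/B-\dim\pi_HV$. So $H$ is tight. As $B\neq0$, we get $H=B_0$, and the two numbers are equal. This proves the claim.

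\textbf{Preparation.} If $B=B_j$, insert a trivial first step $D_1=D_0$ in the flag, with a moderate infinite weight of smaller magnitude than the others.

Move the origin to a very general point, and let $M=(M_i)$ be the derivative of $\st\zeta$ in $x$ there. For $|\tau|\leq N^{1/2}$ we have $\zeta=Mx+O(\delta|x|+|x|^2)$ with $\delta\approx0$. Choose an infinite $\omega\leq t^{1/2}$ with $\omega\delta\approx0$ and $\omega^2\ll r_1$. Replace $x$ by $(\omega/r_1)x$, and apply Lemma \ref{weyl} to $\pi_{D_1}z(0,\tau)$. We obtain a chart with $r_1=\omega$, $\st\zeta=Mx$ and
\begin{equation}\label{affine}
\pi_{D_1}z\approx\lambda(\tau)+a+\omega M_1x.
\end{equation}
Later changes of origin only shift $\tau$ and alter $a$ and the constant term of $\lambda$.

\textbf{Case 1}: the image of $M_1$ lies in $L(B^+/D_1)$ for some $D_1\subseteq B^+\subsetneq B$.

By (C3), $P_1$ maps onto $L(B/B^+)$, so Proposition \ref{tower}(c) applies. By (\ref{affine}), $u^+=\pi_{B^+}z-\pi_{B^+}\lambda$ is bounded. Then $(z,\exp u^+)$ maps to $V(C,B^+)$ and satisfies (C2). It satisfies (C3) with $D_0$ replaced by $B^+$, the first step being dropped if $B^+=D_1$.

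Let $H\supseteq B^+$ be the smallest subgroup with $\pi_Hz$ constant in the expansion in $x$. By the Claim and Remark \ref{tight}, $H$ is tight. By the hypothesis on $z$ it is non-zero, so $H=B_0$. By Fact \ref{ax}, the expansion of the new map has transcendence degree at least $e+\dim B_0/B^+$. This is the dimension of the generic fibre of $V(C,B^+)\to\pi_{B_0}V$. So (C1) holds.

\textbf{Case 2}: there is no such subgroup.

Put $B^+=D_1$, and take $C^+$ from Proposition \ref{tower}, using (b) if $B^+=B_j$. Put $G=C/C^+$, $G'=B/B^+$, $W=W[C/C^+]$ and
$$L=M_1(\{x\mid M_ix\in P_i\text{ for all }i\geq2\}).$$
By (C3), $L$ is complementary to $P_1$.

\textit{Rescaling the fibres.} Let $Y(x,\tau)$ be the fibre of $V(C^+,B^+)$ over $\phi(x,\tau)$. Its coordinates are a component $z'\in LG$ of $z$ and a point $w^+$ in a coset of $G'$. Over a smooth affine open subset of $V(C,B)$, the fibres form a family as in Corollary \ref{family}, once the cosets are trivialized on a finite cover. By the Claim, a smaller box maps to that open set with moderate coordinates.

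Apply the corollary with a sufficiently large moderate $R\gg r_n$. By definable choice and Fact \ref{omin}(b), after shrinking the box one scale $\rho$ is good for all the $Y(x,\tau)$. Its weights are moderate and at least $R$.

Move the origin to a very general point. On its monad, the Chow point of $\rho^{-1}Y(x,\tau)$ has constant standard part. So does every rational function over $k$ in $\phi$ and the entries of $\rho$. These standard parts lie in a countable field $k'\subseteq\C$. Let $\bar Y$ be a component of $\st(\rho^{-1}Y(x,\tau))$ for which $(\bar Y,W_\rho,L)$ is transversal, witnessed by $P^+$. Enlarge $k'$ so that all these standard objects are defined over it.

\textit{Solving the limit system.} The image of $\bar Y$ in $\exp(a)+G'$ has a tangent space which, together with $L$, spans $LG'$. Apply Lemma \ref{torus} to it and to the image of $M_1$. We get a point $\bar y=(\bar\zeta,\bar w)\in\bar Y$, generic over $k'$, with $\bar w$ in the closure of $\exp(a+\operatorname{im}M_1)$. As $\omega$ is infinite, there is an infinitesimal $x_1$ with $\exp(a+\omega M_1x_1)\approx\bar w$. Replace $x$ by $x_1+x/\omega$, and $N$ by $N^{1/2}$. The whole box now lies in the monad.

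Let $\mathcal Y$ be the set of $(x,\tau/N,\zeta',w^+)$ with $(\rho\zeta',w^+)\in Y(x,\tau)$. It is analytic of pure dimension $e+1+\dim\bar Y$. Near $(0,0,\bar y)$, its standard part is the product of a polydisc with $\bar Y$. On this neighbourhood define
$$f=\Big(\tau/N,\ (M_ix\bmod P_i)_{i\geq2},\ \zeta'\bmod P^+,\ \log\big(\exp(\pi_{B^+}z-\lambda(\tau))-w^+\big)\Big).$$
The last entry lies in $LG'$ by (C2), and the differential of its standard part is $M_1dx-du^+$. The source and target of $f$ have the same dimension. A tangent vector killed by $d\st f$ has $du^+=M_1dx\in L$ and $d\zeta'\in P^+$. By transversality $du^+=0$ and $d\zeta'=0$, and then $dx=0$ by (C3). So $\st f$ is a local isomorphism at $(0,0,\bar y)$.

\textit{The new chart.} It follows that $f$, restricted to a small standard neighbourhood, is proper over a box around $\st f(0,0,\bar y)$. It is therefore finite and surjective over that box \cite{Ch}. Set the last entry equal to zero, and take a holomorphic section over a smaller box in the remaining entries. This gives a map to $V(C^+,B^+)$ satisfying (C2). Its variables other than $\tau/N$ are the two middle entries of $f$. There are $e+\dim\bar Y-\dim G'$ of them, as required. Condition (C3) holds with the weights $r_i/\omega$ for $i\geq2$, followed by those of $\rho$.

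The standard part of the section lies in a connected manifold through $(0,0,\bar y)$. So at a very general point, $\st(\zeta',w^+)$ is generic in $\bar Y$ over $k'$. Elements with algebraically independent residues are algebraically independent. Hence, in $K$, the point $(\zeta',w^+)$ has transcendence degree $\dim\bar Y$ over $k(\phi,\rho)$. As $\phi$ is generic over $k$ on the monad, (C1) follows.
\end{proof}

We next construct an arc from which the lifting can start.

\begin{lem}\label{start}
Suppose that $A\neq0$, that $V$ is free, and that $0$ and $A$ are the only tight subgroups. For a suitable $t$, there is an arc on $V$ on which $\pi_Hu$ is non-constant for every $H\neq A$.
\end{lem}

\begin{proof}
By Lemma \ref{arctight}, it suffices to find an arc generic over $k$ with $u$ non-constant. We run the previous proof with $B_0=A$, starting from the trivial arc.

The last step is an instance of Case 2, since in Case 1 with $B^+=0$ we would have $e=0$, and so $H=0$. Before that step, the Claim shows that $(\phi,\tau)$ is generic in $V(C,B)\times\mathbb A^1$ over $K$. So, after the last preparation, we may choose any countable field $k\subseteq k_1\subseteq K$, and run Case 2 with $(\phi,\tau)$ and lifts of the elements of $k_1$ in place of $\phi$ and $k$. The value of the final arc at a very general integer $\tau_0$ is then generic over $k_1(\tau_0)$.

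Let $\ell\leq LA$ be the space of vectors $l$ with $V+(l,0)=V$.

\textit{Suppose $\ell=0$.} The first step gives a chart for $(B_1,A)$. We may take it independent of $\tau$, with weights at least $t^3$. It has $e>0$, by freeness. Put $N=t$, and replace $x$ by $x+\tau t^{-2}v$ for a standard unit vector $v$. In these coordinates, all later charts stay within $O(t^{-5/2})$ of $x_0+\tau t^{-2}v$, for a fixed $x_0$ at which $\st\zeta$ is an immersion. So $z$ is non-constant on the final arc.

Let $k_1$ contain the coefficients of $\lambda-\lambda(0)$, for the polynomial $\lambda$ of the last preparation. Suppose $u$ is constant. Then $V$ contains $(z(\tau_0)+\lambda(\tau)-\lambda(\tau_0),w(\tau_0))$ for all $\tau\in K$. By genericity over $k_1(\tau_0)$, the variety $V$ is invariant under all the vectors $\lambda(\tau)-\lambda(\tau_0)$. They are not all zero, which contradicts $\ell=0$.

\textit{Suppose $\ell\neq0$.} The space $\ell$ is not spanned over $\R$ by periods. Otherwise it would be the Lie algebra of a tight subgroup, hence of $A$, and $w$ would be constant on $V$. Take $l\in\ell$ outside the real span of the periods in $\ell$. Dirichlet's theorem gives an infinite integer $d$ and a period $\mu$ with $|\mu-dl|\leq d^{-c}$, where $c>0$ is standard. Then $\mu\notin\ns\ell$. Write $\mu=l'+v/t$, with $l'\in\ns\ell$ and $v$ a unit vector orthogonal to $\ell$. This defines an infinite $t$, for which $\mu$ is moderate.

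Run the construction with $\log t$ in place of $t$, and with $v$ defined over $k_1$. We get a point $y\in\ns V$ on the graph of $\exp$, whose reduction is generic over $k(v)$. By Lemma \ref{rank}(a) and the \L ojasiewicz inequality, $z-u$ has a definable local inverse at $y$, on a ball whose radius is a negative power of $\log t$. Call it $\psi$, normalized by $\psi(0)=y$. Then
$$\tau\mapsto\psi(\tau v/t)+(\tau l',0),\qquad|\tau|<t^{1/2},$$
is an arc for $t$, generic over $k$, with $\lambda(\tau)=\lambda(0)+\tau\mu$. If $u$ were constant, the reduction of $(v,0)$ would be tangent to $V$ at a point generic over $k(v)$. Then the reduction of $v$ would lie in $\ell$, which is absurd.
\end{proof}

\subsection{Intersections}

\begin{thm}\label{main}
Let $A$ be a complex abelian variety and $V\subseteq TA$ a free and rotund subvariety. Then the points $(z,\exp z)$ of $V$ are Zariski-dense in $V$.
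\end{thm}

\begin{proof}
We use induction on $\dim A$, the case $A=0$ being trivial. If $\dim V>\dim A$, a generic hyperplane section is irreducible and free, and it is rotund by Lemma \ref{rank}(a). It can be chosen not to lie in a given proper subvariety. So we may assume $\dim V=\dim A$.

Let $B$ be a maximal proper tight subgroup, and let $H$ be minimal among the tight subgroups with $H+B=A$. Let $H_1$ be the identity component of $H\cap B$. Take a maximal chain of tight subgroups $H_1\supsetneq\dots\supsetneq H_n=0$.

Call an arc on $\pi_{H_i}V$ \textit{full} if it lies over a single point of $\pi_HV$ which is generic over $\C$, and $H$ is the smallest subgroup containing $H_i$ modulo which $u$ is constant. On a full arc, Fact \ref{ax} gives $\trdeg_K(\tau,z,w)\geq\dim H/H_i+1$. The fibre containing the arc has dimension $\dim H/H_i$. Hence:
\begin{itemize}
\item[(1)] a full arc is Zariski-dense in a component of that fibre, and so it is generic over $\C$;
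\item[(2)] on a full arc, $\tau$ is transcendental over $K(z,w)$.
\end{itemize}
We show that every $\pi_{H_i}V$ has a full arc.

\textit{The case $i=1$.} The variety $\pi_{H_1}V$ is a component of the preimage of $\pi_HV\times\pi_BV$ under an isogeny. By induction, $\pi_HV$ has a Zariski-dense set of points on the graph of $\exp$. Lift each of them to a point $y=(z,\exp z)$ of $T(B/H_1)$. The fibre of $\pi_{H_1}V$ over it contains $y+V'$, for some component $V'$ of the preimage of $\pi_BV$ in $T(H/H_1)$. One $V'$ occurs for a Zariski-dense set of points.

By maximality of $B$, Lemma \ref{start} applies to $V'$. It provides $t$ and an arc on $V'$. By saturation, there is a nonstandard $y$ as above which is moderate and whose image in $\pi_HV$ is generic over $\C$. Translating the arc by $y$ gives a full arc.

\textit{From $i$ to $i+1$.} To ease the notation, divide by $H_{i+1}$. It suffices to lift a subarc so that the smallest $H'$ with $\pi_{H'}u$ constant is tight. Indeed, $H'+H_i=H$ by fullness, so $H'+B=A$, and then $H'=H$ by minimality.

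If $z$ is not constant on the components of generic fibres of $V\to\pi_{H_i}V$, use (1), Proposition \ref{lift} and Lemma \ref{arctight}.

Otherwise $V(0,H_i)\to\pi_{H_i}V$ is generically finite, and $V$ is the full preimage of $V(0,H_i)$. By (1), a subarc lifts to a definable holomorphic map to $V(0,H_i)$ with $z$ moderate. Apply Lemma \ref{weyl} to $z$, and put $u=z-\lambda$. Then $(z,\exp u)$ is an arc on $V$. The function $\pi_{H'}z$ is a polynomial in $\tau$ over $K$, and it is algebraic over $K(\pi_{H_i}z,\pi_{H_i}w)$. By (2) it is constant. By (1) and Remark \ref{tight}, $H'$ is tight.

So $V$ has an arc which is generic over $\C$. Given a proper subvariety of $V$, the value of the arc at a very general integer lies outside it and on the graph of $\exp$. By transfer there is a standard point with these two properties.
\end{proof}

\section{Quasiminimality}

We end with the model-theoretic consequence which motivated Conjecture \ref{eac}.

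\begin{coro}\label{qm}
The complex field expanded by the graph of the exponential of a simple abelian variety is quasiminimal. In particular, so is $(\C,+,\cdot,\wp)$ for every Weierstrass function $\wp$.
\end{coro}

\begin{proof}
Let $A$ be simple. By \cite[Theorem 1.9]{BK18}, the structure is quasiminimal provided that, for all $n$, the graph of the exponential of $A^n$ meets each free and rotund subvariety of $T(A^n)$ in a Zariski-dense set. This is Theorem \ref{main}. For the last assertion, $\wp$ is definable from the exponential of its elliptic curve.
\end{proof}

Zilber's original conjecture, for the multiplicative group, is not covered by our argument. We have used throughout that the periods form a cocompact lattice, so that $\exp$ is controlled by the polynomially bounded structure $\R_{\mathrm{an}}$. This fails for every semiabelian variety with a non-trivial toric part.

\end{document}
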